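\documentclass[a4paper,cleveref,UKenglish]{lipics-v2021}

\usepackage[table]{xcolor}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Esp}{\mathbb{E}}
\DeclareMathOperator{\view}{view}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\newcommand{\new}{\cellcolor{blue!15!white}}

\newcommand{\DecisionProblem}[2]{\begin{description}
\item [Input:] #1
\item [Output:] #2
\end{description}}

\hideLIPIcs
\nolinenumbers

\title{The Borel Domino problem in dimension two and higher}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Theory of computation~Problems, reductions and completeness}
\keywords{Subshift of finite type, domino problem, Borel combinatorics, locally checkable labeling, factor of i.i.d., analytical hierarchy}

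\begin{document}
\maketitle

\begin{abstract}
The Borel Domino problem takes a $\Z^d$ subshift of finite type as input, and asks whether some Borel map that commutes with translations sends every aperiodic binary configuration into it. Gao, Jackson, Krohne and Seward asked for the complexity of this problem, and proved that its continuous analogue is $\Sigma^0_1$-complete for $d\geq2$.

We prove that it is $\Sigma^1_2$-complete for every $d\geq 2$. The reduction writes a nondeterministic computation on a hierarchy of irregular nets, and forces this computation to read the angles of any circle rotation on which it runs.

We also prove that the Baire measurable version is $\Pi^1_2$-complete and that the measurable version is $\Sigma^1_1$-complete. The latter is equivalent to the existence of a factor of i.i.d., which answers a question of Berlow, Bernshteyn, Lyons and Weilacher.
\end{abstract}

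\section{Introduction}

A subshift of finite type (SFT) consists of the colorings of $\Z^d$ that avoid a finite list of patterns. Whether such a coloring exists is the \emph{Domino problem}, which is $\Pi^0_1$-complete for $d\geq 2$~\cite{Berger}. Descriptive combinatorics, where SFTs are known as locally checkable labeling problems, asks for a way of building a coloring without choosing an origin. One is given an aperiodic binary configuration with which to break symmetry, and the output must commute with translations. On $\Z^2$, a proper $4$-coloring can be produced by a continuous map, a proper $3$-coloring by a Borel map but by no continuous one, and a checkerboard by no Borel map~\cite{GJKS,GJKSBorel}.

Gao, Jackson, Krohne and Seward \cite[Section~4.1]{GJKS} asked for the complexity of the resulting decision problems. They proved that the continuous one is $\Sigma^0_1$-complete for $d\geq 2$, and left open the Borel one (\textbf{BD}): \emph{given an SFT $X$, is there a Borel equivariant map from the aperiodic binary configurations to $X$?} The definition gives the upper bound $\Sigma^1_2$. The problem is decidable for $d=1$~\cite{GRpaths}, and to our knowledge it was not known to lie outside the arithmetical hierarchy for any $d$.

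The closest hardness results have an infinite object as input. Todor\v{c}evi\'c and Vidny\'anszky \cite{TV} proved $\boldsymbol\Sigma^1_2$-completeness when the coloring problem is fixed and the Borel graph varies. Bernshteyn \cite{Bernshteyn} proved $\boldsymbol\Sigma^1_1$-completeness for Baire measurable colorings of a fixed action, when the subshift varies and need not be of finite type. For SFTs, Berlow, Bernshteyn, Lyons and Weilacher \cite{BBLW} separated several notions of solvability on $\Z^d$, and Weilacher \cite{Weilacher} separated the finite Baire classes on free groups.\medskip

In this paper, we show that \textbf{BD} reaches its upper bound as soon as $d\geq2$, and we also determine the complexity of its Baire measurable and measurable versions.

We start from the idea that Callard and Hellouin de Menibus \cite{CH} used for the aperiodic Domino problem. They write the $\ell$-th state of a nondeterministic run on the $\ell$-th level of a Toeplitz structure, and each visit to a distinguished state breaks periods at the scale of its level. Local rules cannot demand infinitely many visits, but aperiodicity can. We keep this mechanism: in our SFT, a run that stops making progress leaves a periodic structure behind, and no Borel map can produce one.

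Two obstacles remain. First, a Borel map cannot produce a Toeplitz structure either, so the computation has to run on irregular nets. Second, going beyond $\Sigma^1_1$ requires feeding a real number to the computation, while an SFT has no access to the point being colored. Our computation reads samples of sites that are handed up the hierarchy. On a circle rotation these samples must avoid an arc, and we require them to be so evenly spread that this reveals the angles of the rotation.

The sections are arranged as follows.
\begin{itemize}
\item \Cref{sec:def} defines the problems and proves the upper bounds for the first two;
\item \Cref{sec:towers} shows that an SFT can enforce any polynomial-time rule on a hierarchy of nets;
\item \Cref{sec:borel} proves that \textbf{BD} is $\Sigma^1_2$-complete for $d\geq 2$;
\item \Cref{sec:variants} treats Baire measurable and measurable colorings. In particular, it proves the equality $\mathtt{FIID}(\Z^d)=\mathtt{MEASURE}(\Z^d)$, left open in \cite{BBLW}.
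\end{itemize}

The table below gives the complexity for each kind of coloring; shaded cells are proved here.

\begin{center}
\begin{tabular}{l|c|c}
Colorings & $d=1$ & $d\geq2$\\ \hline
arbitrary & decidable & $\Pi^0_1$-complete\\
continuous & decidable & $\Sigma^0_1$-complete\\
measurable, or factor of i.i.d. & decidable & \new$\Sigma^1_1$-complete\\
Baire measurable & decidable & \new$\Pi^1_2$-complete\\
Borel & decidable & \new$\Sigma^1_2$-complete
\end{tabular}
\end{center}

Several other ingredients have earlier sources. \Cref{sec:towers} adapts the self-simulation of G\'acs \cite{Gacs} and of Durand, Romashchenko and Shen \cite{DRS}. The impossibility of a periodic coloring is used to enforce non-local conditions in \cite{BBLW,Weilacher}, and category arguments on minimal systems give obstructions in \cite{GJKSforcing,BBLW}. Our bound on the number of families is the marker argument of \cite{JKL}. The samples are built by the merge-and-reduce method of computational geometry~\cite{CM}, and Borel uniformization is a source of $\boldsymbol\Sigma^1_2$-hardness in \cite{AK}.

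\section{Definitions and notations}\label{sec:def}

\subsection{Subshifts and colorings of actions}

We write $|v|$ for the sup norm on $\Z^d$, $B(x,r)$ for the closed ball, and $\T=\mathbb R/\Z$. An SFT $X\subseteq\Sigma^{\Z^d}$ is given by a finite alphabet $\Sigma$ and finitely many forbidden patterns.

A \emph{free Borel action} is a free action of $\Z^d$ by Borel maps on a standard Borel space $\Omega$. We write it $(\omega,v)\mapsto\omega+v$, so that each orbit is a copy of $\Z^d$ without an origin. The basic example is the shift action on the set $F(2^{\Z^d})$ of binary configurations with no non-zero period.

\begin{definition}[Coloring of an action]
An \emph{$X$-coloring} of $\Omega$ is a map $c:\Omega\to\Sigma$ such that $(c(\omega+v))_{v\in\Z^d}\in X$ for every $\omega\in\Omega$.
\end{definition}

An $X$-coloring is thus the same thing as an equivariant map $\Omega\to X$. We use three known facts about free actions.

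\begin{theorem}\label{th:markers}
Let $\Omega$ be a free Borel action and $L\geq2$.
\begin{enumerate}
\item \cite{ST} There is a Borel equivariant map $\Omega\to F(2^{\Z^d})$.
\item \cite{KST} Some Borel set meets each orbit in a maximal set of points at pairwise distance~$>L$.
\item \cite[Theorem 3.1]{GJ} The orbits have a Borel partition into boxes with sides $L$ or $L+1$.
\end{enumerate}
\end{theorem}

\subsection{The analytical hierarchy}

A set of integers $n$ is $\Sigma^1_1$, $\Sigma^1_2$ or $\Pi^1_2$ if it is defined, respectively, by a formula
\[\exists z\,\varphi(n,z),\qquad \exists y\,\forall z\,\varphi(n,y,z),\qquad \forall y\,\exists z\,\varphi(n,y,z),\]
where $y,z$ range over $2^\N$ and $\varphi$ is arithmetical. Completeness refers to many-one reductions. We write $\leq_T$ for Turing reducibility, $A'$ for the jump of $A$, and $\Delta^1_1(g)$ for the sets that are hyperarithmetical in $g$. See \cite{Sacks,Kechris} for background.

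\begin{theorem}[Enderton and Putnam \cite{EP}]\label{th:EP}
If $g\leq_T A_m$ and $A_{m+1}'\leq_T A_m$ for all $m\in\N$, then $A_0$ computes every set in $\Delta^1_1(g)$.
\end{theorem}

This is the usual consequence of their lemma, by which $A''$ computes $g^{(\lambda)}$ whenever $\lambda$ is a $g$-computable limit ordinal and $A$ computes $g^{(\alpha)}$ for all $\alpha<\lambda$. Indeed, induction on $\alpha$ then shows that every $A_m$ computes $g^{(\alpha)}$.

Let $\mathcal A$ denote the $\sigma$-algebra generated by the analytic sets. Its members have the Baire property in any Polish space, and it is stable under Borel preimages.

\begin{theorem}[Uniformization {\cite[18.1 and 18.6]{Kechris}}]\label{th:unif}
Let $Y,Z$ be Polish spaces and $E\subseteq Y\times Z$ a Borel set. If every section $E_y$ is non-empty, $E$ contains the graph of an $\mathcal A$-measurable map $Y\to Z$. If every section is non-meager, it contains the graph of a Borel map.
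\end{theorem}

\subsection{The Borel Domino (\textbf{BD}) problem and its variants}

\begin{definition}[Borel Domino problem (\textbf{BD})]~
\DecisionProblem{A $\Z^d$ SFT $X$.}{Is there a Borel equivariant map $F(2^{\Z^d})\to X$?}
\end{definition}

By \Cref{th:markers}(1), this asks whether every free Borel action has a Borel $X$-coloring. Following \cite{BBLW}, we consider three variants.
\begin{description}
\item[BaireD] Does every free Borel action on a Polish space have a Baire measurable $X$-coloring?
\item[MeasD] Does every free Borel action, with any Borel probability measure $\mu$ (invariant or not), have a $\mu$-measurable $X$-coloring?
\item[FiidD] Is there a measurable equivariant map $[0,1]^{\Z^d}\to X$, defined almost everywhere for the product Lebesgue measure? Such a map is a \emph{factor of i.i.d.}
\end{description}

\begin{proposition}\label{prop:upper}
\textbf{BD} is $\Sigma^1_2$, \textbf{BaireD} is $\Pi^1_2$ and \textbf{FiidD} is $\Sigma^1_1$.
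\end{proposition}

\begin{proof}
Being the Borel code of an $X$-coloring of $F(2^{\Z^d})$ is a $\Pi^1_1$ property, so \textbf{BD} is $\Sigma^1_2$.

A free Borel action on a non-empty Polish space has a Baire measurable $X$-coloring if and only if there are a dense $G_\delta$ set $D$ and a continuous $c:D\to\Sigma$ such that, for comeager many $\omega$, the partial configuration $v\mapsto c(\omega+v)$ extends to an element of $X$. For the ``if'' direction, choose an extension on each orbit where there is one, and any element of $X$ on the other orbits; the result agrees with $c$ on a comeager set. Since the quantifier ``for comeager many'' preserves $\Sigma^1_1$ \cite{Kechris73}, the condition is $\Sigma^1_1$ in a code for the space and the action. Being such a code is $\Pi^1_1$, so \textbf{BaireD} is $\Pi^1_2$.

Finally, $X\in\textbf{FiidD}$ if and only if there are maps $c_n:[0,1]^{\Z^d}\to\Sigma$, each depending on finitely many binary digits, such that $\Prob(c_n\neq c_{n+1})\leq2^{-n}$ and $c_n$ creates a forbidden pattern at the origin with probability at most $2^{-n}$. This is a $\Sigma^1_1$ condition.
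\end{proof}

\begin{proposition}\label{prop:dim}
Each of \textbf{BD}, \textbf{BaireD} and \textbf{MeasD} in dimension $2$ reduces to the same problem in any dimension $d>2$.
\end{proposition}

\begin{proof}
Keep the same forbidden patterns, placed in $\Z^2\times\{0\}$. A coloring of a $\Z^d$ action is valid exactly when it is valid for the restricted $\Z^2$ action. Conversely, a free $\Z^2$ action on $\Omega$ gives a free $\Z^d$ action on $\Omega\times\Z^{d-2}$, which we equip with the product topology or with the measure $\mu\otimes\delta_0$. A coloring of this action restricts to a coloring of $\Omega\times\{0\}$ with the same regularity.
\end{proof}

From now on $d=2$, except in \Cref{sec:measure}.

\section{Towers of nets and their simulation by SFTs}\label{sec:towers}

\subsection{Nets, towers and rules}

Set $r_k=2^{k^2}$, so that $r_{k+1}=2^{2k+1}r_k$.

\begin{definition}[Nets]
A \emph{$k$-net} is a set $M\subseteq\Z^2$ whose points, called \emph{markers}, are at pairwise distance $>r_k$, and such that every site is within distance $r_k$ of a marker. Two markers are \emph{neighbors} if their distance is at most $3r_k$; each marker is its own neighbor.
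\end{definition}

\begin{claim}\label{claim:nets}
In a $k$-net:
\begin{enumerate}
\item for an integer $A\geq1$, a ball of radius $Ar_k$ contains at most $4A^2$ markers;
\item the markers within distance $r_k$ of a connected set of sites form a connected set for the neighbor relation.
\end{enumerate}
\end{claim}
\begin{claimproof}
The ball is covered by $(2A)^2$ squares of diameter $r_k$. For the second point, markers within $r_k$ of two equal or adjacent sites are at distance at most $2r_k+1$.
\end{claimproof}

\begin{definition}[Towers and rules]
A \emph{labeled $k$-net} is a $k$-net $M_k$ with a map $a_k:M_k\to\{0,1\}^{k^{11}}$. Its \emph{view} from a site $x$ is
\[\view_k^A(x)=\{(y-x,a_k(y)) : y\in M_k,\ |y-x|\leq Ar_k\}.\]
A \emph{tower} from level $k_0$ is a sequence of labeled $k$-nets $(M_k,a_k)_{k\geq k_0}$. A \emph{rule} is an algorithm $P$ given with a polynomial bound on its running time. A tower \emph{obeys} $P$ if $P$ accepts $(1^k,\view^{10}_k(x),\view^{10}_{k+1}(x))$ for all $k\geq k_0$ and $x\in M_k$.
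\end{definition}

Markers of different levels are considered distinct even if they occupy the same site. Towers form a compact space on which $\Z^2$ acts by translation.

\begin{theorem}\label{th:sim}
From a rule $P$ and an integer $k_1$, one can compute $k_0\geq k_1$ and an SFT $X_P$ such that there are Borel equivariant maps in both directions between $X_P$ and the space of towers from level $k_0$ that obey $P$.
\end{theorem}

The proof has three steps:
\begin{enumerate}
\item \Cref{sec:XP} attaches Boolean constraints to each labeled net, and defines $X_P$;
\item \Cref{sec:decode} reads a solution at level $k+1$ from a solution at level $k$;
\item \Cref{sec:encode} solves all the levels of a tower simultaneously.
\end{enumerate}

\subsection{\texorpdfstring{$X_P$}{X\_P}: a self-simulating system of constraints}\label{sec:XP}

\paragraph*{Variables and constraints of a marker}

We use the tableau circuit of a one-tape Turing machine $\mathcal M$ (see \cite[Chapter 6]{AB}). For an input length $\ell$ and a time $t$, it has $O_{\mathcal M}((\ell+t)^2)$ gates of fan-in at most $2$, and outputs $1$ exactly when $\mathcal M$ accepts within $t$ steps. The type and the predecessors of its $j$-th gate are computable in time polynomial in $|\mathcal M|+\log(\ell+t)$.

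Fix $\mathcal M$, a large $k$ and a labeled $k$-net. Each marker $x$ owns the following Boolean variables.
\begin{itemize}
\item A \emph{memory} of $k^{12}$ bits. By \Cref{claim:nets}, this is enough to store a view $\view^{20}_{k+1}$.
\item For each non-empty $R\subseteq\{0,1\}^3$, a list of $200$ triples of variables, called \emph{$R$-triples}. The variables in these triples are the \emph{relays} of $x$.
\item A \emph{switch} $\sigma(u,u')$ for each relay $u$ of $x$ and each relay $u'$ of a neighbor of $x$.
\item The \emph{gates} of the tableau circuit of $\mathcal M$ for the time $t_k=2^{\lfloor k/4\rfloor}$.
\end{itemize}
The \emph{input of $x$} is the tuple
\[\big(\mathcal M,\ 1^k,\ \view^{10}_k(x),\ \text{the memories of the neighbors of }x,\ \text{the switches of }x\big).\]
Neighbors are listed in lexicographic order, and each field is padded to a fixed length, polynomial in $|\mathcal M|+k$. The \emph{constraints of $x$} are:
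\begin{description}
\item[(C1)] each input gate equals the corresponding constant or variable in the input of $x$, each other gate is computed correctly from its predecessors, and the output gate equals $1$;
\item[(C2)] the value of each $R$-triple of $x$ belongs to $R$;
\item[(C3)] for each switch of $x$, $\sigma(u,u')=1$ implies $u=u'$.
\end{description}
Repeating variables if necessary, we write each constraint as $(u_1,u_2,u_3)\in R$ with $R\neq\emptyset$. A variable of $x$ occurs in at least one constraint of $x$, and only in constraints of neighbors of $x$.

For large $k$, the constraints of $x$ can be numbered by integers $0\leq j<2^k$, some numbers being unused. Name a variable by the relative position of its owner and by an index. Then the $j$-th constraint is computable from $\mathcal M$, $k$, $j$ and $\view_k^{10}(x)$ in time polynomial in $|\mathcal M|+k$.

\paragraph*{Placing level $k+1$ on the relays of level $k$}

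Suppose that we are also given a labeled $(k+1)$-net. The \emph{cross} of the $j$-th constraint of $y\in M_{k+1}$ is the connected set
\[\{y+v : |v|\leq 4r_{k+1},\ \text{and } v_1=3jr_k\text{ or }v_2=3jr_k\}.\]
Note that $0\leq 3jr_k\leq r_{k+1}$. The constraint \emph{passes by} $x\in M_k$ if its cross meets $B(x,r_k)$.

\begin{claim}\label{claim:cross}
If $y,y'\in M_{k+1}$ are neighbors, every cross of $y$ meets every cross of $y'$. At most $200$ constraints pass by a given $x\in M_k$.
\end{claim}
\begin{claimproof}
The crosses numbered $j$ and $j'$ both contain $(y_1+3jr_k,\ y'_2+3j'r_k)$. If a constraint of $y$ passes by $x$, then $|y-x|\leq5r_{k+1}$, which leaves at most $100$ choices for $y$. One coordinate of $x-y$ is then within $r_k$ of $3jr_k$, which leaves at most two choices for $j$.
\end{claimproof}

List the constraints that pass by $x$ in the lexicographic order of $(y-x,j)$. If the $i$-th one is $(u_1,u_2,u_3)\in R$, we \emph{assign} it to the $i$-th $R$-triple of $x$, and we call $u_1,u_2,u_3$ the respective \emph{guests} of the three relays of this triple. All other relays have no guest. The guests of the relays of $x$ are computable in polynomial time from $\mathcal M$, $1^k$ and $\view_{k+1}^{20}(x)$.

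\paragraph*{The verifier}

Let $\mathcal V$ be a machine that, on the input of a marker $x$ of level $k$, checks the following.
\begin{description}
\item[(V1)] The memory of each neighbor $x'$ encodes, relative to $x'$, a set of points of $B(x',20r_{k+1})$ at pairwise distance $>r_{k+1}$, with labels of length $(k+1)^{11}$. The labeled sets stored by $x$ and $x'$ agree on the intersection of their balls. Every site of $B(x,r_k)$ is within $r_{k+1}$ of a point stored by $x$.
\item[(V2)] $P$ accepts $(1^k,\view_k^{10}(x),\view^{10}_{k+1}(x))$, where the last view is read in the memory of $x$.
\item[(V3)] Each switch $\sigma(u,u')$ of $x$ equals $1$ if and only if $u$ and $u'$ have the same guest, where guests are computed from the memories.
\end{description}
The covering condition in (V1) involves a bounded number of squares, and (V3) involves a bounded number of constraints of level $k+1$. Hence $\mathcal V$ runs in time polynomial in $|\mathcal M|+k$.

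The machine $\mathcal V$ receives $\mathcal M$ as part of its input, so we may now take $\mathcal M=\mathcal V$. All our bounds are explicit. We can therefore compute $k_0\geq k_1$ such that every $k\geq k_0$ is large in the sense used above, and such that $\mathcal V$ halts within $t_k$ steps on all inputs of level $k\geq k_0$.

A configuration of $X_P$ consists of a labeled $k_0$-net, together with values for the variables of its markers that satisfy all their constraints. This uses a finite alphabet and conditions of bounded range, so $X_P$ is an SFT, computable from $P$ and $k_1$.

\subsection{From a configuration to a tower}\label{sec:decode}

Consider a labeled $k$-net, $k\geq k_0$, with a solution of its constraints. By (C1), $\mathcal V$ accepts the input of every marker.

For a site $z$, the markers in $B(z,20r_{k+1})$ are those within $r_k$ of $B(z,20r_{k+1}-r_k)$. They form a connected set by \Cref{claim:nets}, so by (V1) their memories agree about $z$. All memories are thus views of a single labeled set $(M_{k+1},a_{k+1})$. It is a $(k+1)$-net by (V1), and $P$ accepts at every marker of level $k$ by (V2).

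Let $u$ be a variable of $y\in M_{k+1}$. It occurs in a constraint of $y$, whose cross meets the cross of every other constraint containing $u$ (\Cref{claim:cross}). The union of these crosses is connected. By \Cref{claim:nets}, the markers that own a relay with guest $u$ form a non-empty connected set. By (V3) and (C3), all these relays have the same value, and we give this value to $u$. Every constraint of level $k+1$ is assigned to some triple, so it is satisfied by (C2).

By induction, a configuration of $X_P$ determines a tower that obeys $P$. This map is continuous and equivariant.

\subsection{From a tower to a configuration}\label{sec:encode}

Consider a tower that obeys $P$. At each marker $x$ of each level $k$, store $\view^{20}_{k+1}(x)$ in the memory, set the switches as in (V3), and evaluate the gates. Then (C1) holds. Since the circuit reads no relay, these values depend only on levels $k$ and $k+1$ of the tower.

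\paragraph*{Relays of infinite level}

A relay should copy its guest, but this guest may be a relay in turn, and so on forever. Compactness would provide consistent values, but we need a choice that is Borel and equivariant.

Give each $R$-triple the lexicographically least element of $R$ as its \emph{default} value. The default of a variable that is not a relay is the value set above. Starting from any variable $u$, pass from a relay to its guest for as long as possible. If the resulting sequence is finite, the value of $u$ is the default of its last term. If it is infinite, the value of $u$ is the $\limsup$ of the defaults of its terms.

Every relay now has the same value as its guest, so (C3) holds at all levels. To check (C2), take an $R$-triple. If no constraint is assigned to it, it has its default value, which lies in $R$. Otherwise its values are those of the three variables of a constraint of the next level, with the same relation $R$. If that constraint is of type (C1) or (C3), we are done. If not, its variables form an $R$-triple and we repeat the argument.

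Should this never stop, the sequence starting from the $i$-th relay of our triple contains only $i$-th relays of $R$-triples. The triple then has its default value, which lies in $R$.

Level $k_0$ is therefore a configuration of $X_P$. The construction is Borel and uses only relative positions, so it is equivariant. This proves \Cref{th:sim}.

\section{\texorpdfstring{$\Sigma^1_2$}{Sigma12}-completeness for \texorpdfstring{$\Z^d$}{Zd} SFTs, \texorpdfstring{$d\geq2$}{d>=2}}\label{sec:borel}

\begin{theorem}\label{th:main}
For every $d\geq2$, \textbf{BD} is $\Sigma^1_2$-complete.
\end{theorem}

\subsection{Outline of the proof}

By \Cref{prop:upper,prop:dim}, it remains to prove hardness for $d=2$.

A \emph{shape} is a finite subset of $\Z^2$. In this section, a \emph{tree} is a computable prefix-closed set $T$ of finite words whose letters are pairs (shape, integer). We write an infinite branch as $(g,w)$, where $g$ is a sequence of shapes and $w\in\N^\N$. One can think of a branch as a nondeterministic run, in which each new letter is a visit to the distinguished state of \cite{CH}.

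\begin{definition}[Spectrum]
For a sequence of shapes $g=(g_n)_{n\in\N}$ and an integer $A\geq2$, let
\[\Spec_A(g)=\{\xi\in\T^2 : \text{for each $n$, the set $\langle\xi,g_n\rangle\subseteq\T$ misses an open arc of length $1/A$}\},\]
and $\Spec(g)=\bigcup_A\Spec_A(g)$. We say that $g$ is \emph{rich} if every $\Spec_A(g)$ is finite.
\end{definition}

\begin{lemma}\label{lem:spec}
Richness is an arithmetical property. If $g$ is rich and $\xi\in\Spec(g)$, then $\xi\leq_T g$.
\end{lemma}
\begin{proof}
The length of the largest gap of $\langle\xi,g_n\rangle$ is a computable function of $\xi$ and $g_n$. So $\Spec_A(g)$ is effectively closed relative to $g$, uniformly in $A$. It is finite if and only if there is an $m$ such that, for every rational $\varepsilon>0$, it contains no $m$ points at pairwise distance $\geq\varepsilon$. By compactness, this last condition is $\Sigma^0_1$ in $g$. Finally, an isolated point of an effectively closed subset of $\T^2$ is computable, and this fact relativizes to $g$.
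\end{proof}

The reduction is built as follows:
\begin{enumerate}
\item \Cref{sec:XT} associates an SFT $X_T$ with a tree $T$;
\item \Cref{sec:rotation} extracts, from a coloring of the rotation by $\xi$, a branch $(g,w)$ with $\xi\in\Spec(g)$;
\item \Cref{sec:sketch} colors any free action, provided that a branch $(g,w)$ can be chosen for each rich $g$;
\item \Cref{sec:reduction} encodes a $\Sigma^1_2$ statement in the existence of a Borel choice.
\end{enumerate}

\subsection{\texorpdfstring{$X_T$}{X\_T}: the SFT associated with a tree}\label{sec:XT}

\paragraph*{Ancestors and families}

In a tower, the \emph{parent} $p(x)$ of $x\in M_k$ is the nearest marker of $M_{k+1}$, ties being broken lexicographically. The \emph{ancestors} of a site $z$ are its nearest marker $z_{k_0}\in M_{k_0}$, with the same convention, and the markers $z_{k+1}=p(z_k)$. We have $|z_k-z|\leq\sum_{j\leq k}r_j\leq2r_k$.

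Two sites are in the same \emph{family} if their ancestors coincide from some level on. The \emph{cell} of $y\in M_k$ is $C(y)=\{z: z_k=y\}$. For $k_0\leq j\leq k$, it is the disjoint union of the cells of the \emph{descendants} of $y$ of level $j$, that is, of the $x\in M_j$ with $p^{k-j}(x)=y$. A marker belongs to the family that contains its cell.

\begin{claim}\label{claim:families}
There are at most $36$ families. For $y\in M_k$, we have $B(y,r_k/4)\subseteq C(y)\subseteq B(y,2r_k)$.
\end{claim}
\begin{claimproof}
Given $37$ sites, their ancestors of a large level $k$ lie in a ball of radius $3r_k$. Two of them coincide by \Cref{claim:nets}.

A site within $r_k/2$ of $y$ is closer to $y$ than to any other marker of $M_k$. This settles the first inclusion for $k=k_0$. For $k>k_0$ and $|z-y|\leq r_k/4$, it applies to $z_{k-1}$, as $2r_{k-1}\leq r_k/4$. The second inclusion was noted above.
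\end{claimproof}

\paragraph*{The rule}

Let $T_k$ consist of the empty word and of the words whose binary code has length at most $k$ and is accepted within $k$ steps by the algorithm for $T$. The label of $x\in M_k$ has three layers:
\begin{itemize}
\item a \emph{word} $s(x)\in T_k$;
\item a \emph{phase} $\theta(x)\in\Z/37\Z$;
\item a \emph{sample} $F(x)\subseteq B(x,2r_k)$ of at most $k^8$ sites, stored relative to $x$.
\end{itemize}
This fits in $k^{11}$ bits for large $k$. Let $S_k=\bigcup_{x\in M_k}F(x)$. We require:
\begin{description}
\item[(R1)] $s(x)$ is a prefix of $s(p(x))$;
\item[(R2)] if $s(x)=s(p(x))$, then $\theta(p(x))-\theta(x)\equiv(p(x)-x)_1 \pmod{37}$;
\item[(R3)] $F(x)$ contains a translate of each shape that occurs in $s(x)$;
\item[(R4)] $S_{k+1}\subseteq S_k$.
\end{description}
The marker $x$ checks (R4) inside $B(x,r_k)$, for which its two views suffice. These conditions therefore form a rule. We let $X_T$ be the SFT given by \Cref{th:sim} for this rule, where $k_1$ is an absolute constant beyond which all the estimates of this section hold.

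\subsection{Colorings of circle rotations}\label{sec:rotation}

In a tower that obeys the rule, a site $z$ is \emph{recurrent} if $s(z_k)\neq s(z_{k+1})$ for infinitely many $k$. The words $s(z_k)$ then converge to a branch of $T$, which we call the branch of $z$.

Let $I$ be the $G_\delta$ set of all $\xi\in\T^2$ such that $\langle\xi,v\rangle\neq0$ for every non-zero $v\in\Z^2$. For $\xi\in I$, let $\Omega_\xi$ be the circle $\T$ on which $v$ acts by $t\mapsto t+\langle\xi,v\rangle$. This action is free. By \Cref{th:sim}, an $X_T$-coloring of $\Omega_\xi$ puts a tower on each orbit.

\begin{lemma}\label{lem:rotation}
Let $\xi\in I$ and let $c$ be an $X_T$-coloring of $\Omega_\xi$.
\begin{enumerate}
\item If $c$ is Lebesgue measurable, then $T$ has an infinite branch.
\item If $c$ is Baire measurable, then there is a non-meager set of recurrent points whose branch $(g,w)$ satisfies $\xi\in\Spec(g)$.
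\end{enumerate}
\end{lemma}

\begin{proof}
Consider a tower on $\Z^2$ with no recurrent site. By (R2), for each site $z$, the residue $\theta(z_k)-(z_k)_1$ modulo $37$ is eventually constant. Its limit depends only on the family of $z$. By \Cref{claim:families}, the set $\Theta$ of these limits is a non-empty proper subset of $\Z/37\Z$. Moving the origin by $v$ replaces $\Theta$ by $\Theta+v_1$.

Suppose that the recurrent points of $\Omega_\xi$ form a null set (resp.\ a meager set). Then $\Theta$ is a measurable (resp.\ Baire measurable) function on an invariant conull (resp.\ comeager) set. It is invariant under the irrational rotation by $37\xi_1$, hence constant almost everywhere (resp.\ on a comeager set). Rotating by $\xi_1$ gives $\Theta=\Theta+1$, which is impossible. This proves the first point, and shows in the second case that the recurrent points form a non-meager set.

Now let $c$ be Baire measurable. A ball of radius $r_{k_0}$ in an orbit meets at most $36$ samples of level $k_0$, so it contains at most $36k_0^8<r_{k_0}^2$ points of $S_{k_0}$. The complement of $S_{k_0}$ in $\T$ thus meets every orbit, and is non-meager. As it has the Baire property, it is comeager in some open arc $J$. Hence, for comeager many $t$, the orbit of $t$ avoids $S_{k_0}\cap J$.

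Let $t$ be such a point, and suppose it is recurrent with branch $(g,w)$. By (R3) and (R4), for each $n$ there is $v\in\Z^2$ such that $t+\langle\xi,v+g_n\rangle\subseteq S_{k_0}$. So $\langle\xi,g_n\rangle$ misses a translate of $J$, and $\xi\in\Spec(g)$.
\end{proof}

\subsection{Colorings of arbitrary free actions}\label{sec:sketch}

\begin{proposition}\label{prop:color}
Suppose that $(g,\zeta(g))$ is a branch of $T$ for every rich $g$. If $\zeta$ is Borel (resp.\ $\mathcal A$-measurable), then every free Borel action has a Borel (resp.\ $\mathcal A$-measurable) $X_T$-coloring.
\end{proposition}

Fix a free Borel action $\Omega$. \Cref{th:markers}(2) gives Borel sets $M_k$, $k\geq k_0$, that meet every orbit in a $k$-net. We first choose the samples, then the words and the phases.

\paragraph*{Sketches}

Identify an orbit with $\Z^2$, and set $\widehat\mu(\xi)=\sum_v\mu(v)e^{2i\pi\langle\xi,v\rangle}$ for a finitely supported measure $\mu$. The inequalities below do not depend on the choice of the origin.

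We define by induction a measure $\mu_y$ on $C(y)$ of total mass $|C(y)|$, the \emph{sketch} of $y\in M_k$. If $k=k_0$, let $\nu_y$ be the counting measure on $C(y)$. Otherwise, let $\nu_y=\sum_{p(x)=y}\mu_x$.

\begin{claim}\label{claim:sample}
There are points $v_1,\dots,v_{k^7}\in\supp\nu_y$ such that $\mu_y=|C(y)|\,k^{-7}\sum_i\delta_{v_i}$ satisfies
\[|\widehat{\mu_y}(\xi)-\widehat{\nu_y}(\xi)|\leq k^{-2}|C(y)|\quad\text{for all }\xi\in\T^2.\]
\end{claim}
\begin{claimproof}
Put the origin at $y$, and draw the $v_i$ independently from $\nu_y/|C(y)|$. Let $f=(\widehat{\mu_y}-\widehat{\nu_y})/|C(y)|$. For a fixed $\xi$, Hoeffding's inequality for the real and imaginary parts gives
\[\Prob\big(|f(\xi)|>k^{-2}/2\big)\leq4\exp(-k^3/32).\]
As $C(y)\subseteq B(y,2r_k)$, the function $f$ is $16\pi r_k$-Lipschitz. It is therefore enough to have $|f|\leq k^{-2}/2$ on a grid of $O(k^4r_k^2)=\exp(O(k^2))$ points. For large $k$, this has positive probability.
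\end{claimproof}

We take the lexicographically least suitable tuple $(v_i-y)_i$, which is a Borel choice. The \emph{shape of $y$} is $\supp\mu_y-y$.

\begin{lemma}\label{lem:rich}
If $g_n$ is the shape of a marker of level $k_0+n$ for every $n$, then $g$ is rich.
\end{lemma}

\begin{proof}
Fix $A$. There are $H\in\N$ and $\delta>0$ such that every probability measure on $\T$ that vanishes on an open arc of length $1/A$ has a Fourier coefficient of modulus at least $\delta$ at some $1\leq h\leq H$. Otherwise, a sequence of measures vanishing on a fixed open arc would converge weakly to the Lebesgue measure.

Fix integers $j\geq\max(k_0,2/\delta)$ and $m>20000\,r_j^2/\delta^2$, and suppose that $\Spec_A(g)$ is infinite. Multiplication by $h\geq1$ is finite-to-one on $\T^2$. So we can choose $\xi^1,\dots,\xi^m\in\Spec_A(g)$ such that the sets $\Xi_i=\{h\xi^i:1\leq h\leq H\}$ are pairwise disjoint. Let $\Xi$ be their union.

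Let $y$ be a marker of a large level $k$ with shape $g_{k-k_0}$, and write $C=C(y)$. By the choice of $H$ and $\delta$, each $\Xi_i$ contains some $\xi$ with $|\widehat{\mu_y}(\xi)|\geq\delta|C|$. Let $\lambda$ be the sum of the sketches of the descendants of $y$ of level $j$. Summing \Cref{claim:sample} over the descendants of levels $j+1,\dots,k$ gives
\[|\widehat{\mu_y}-\widehat\lambda|\leq|C|\sum_{i>j}i^{-2}\leq|C|/j\leq\delta|C|/2.\]
Therefore
\[\sum_{\xi\in\Xi}|\widehat\lambda(\xi)|^2\geq m\delta^2|C|^2/4>5000\,r_j^2|C|^2.\]

We now bound this sum from above. The sketches of level $j$ have disjoint supports and masses at most $25r_j^2$, so $\sum_v\lambda(v)^2\leq25r_j^2|C|$. The measure $\lambda$ is supported in $B=B(y,2r_k)$, and $|B|\leq25r_k^2\leq100|C|$ by \Cref{claim:families}. As $k\to\infty$, the Gram matrix in $\ell^2(B)$ of the functions $|B|^{-1/2}e^{2i\pi\langle\xi,\cdot\rangle}$, $\xi\in\Xi$, tends to the identity. For large $k$ its norm is at most $2$, whence
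\[\sum_{\xi\in\Xi}|\widehat\lambda(\xi)|^2\leq2|B|\sum_v\lambda(v)^2\leq5000\,r_j^2|C|^2.\]
This is a contradiction.
\end{proof}

\paragraph*{Labels}

\begin{proof}[Proof of \Cref{prop:color}]
Order the shapes according to a fixed enumeration by $\N$. For a family $\tau$, let $g^\tau_n$ be the least shape of a marker of level $k_0+n$ in $\tau$. By \Cref{lem:rich}, $g^\tau$ is rich, so $\beta^\tau=(g^\tau,\zeta(g^\tau))$ is a branch of $T$.

\emph{Samples.} For $y\in M_k$ and $k_0\leq j\leq k$, we choose a descendant $D_j(y)$ of level $j$. Set $D_k(y)=y$. For $j<k$, let $D_j(y)$ have the least shape among the markers $D_j(x)$ with $p(x)=y$, ties being broken lexicographically. By induction, $D_j(y)$ has the least shape among all the descendants of $y$ of level $j$. Define
\[F(y)=\bigcup_{k_0\leq j\leq k}\supp\mu_{D_j(y)}.\]
This is a subset of $C(y)$ with at most $k^8$ elements. For $k>k_0$ it is contained in $\bigcup_{p(x)=y}F(x)$, because $\supp\mu_y\subseteq\supp\nu_y$. So (R4) holds.

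\emph{Words.} For $y\in M_k$ in the family $\tau$, let $s(y)$ be the longest prefix $s$ of $\beta^\tau$ such that:
\begin{itemize}
\item $s\in T_k$;
\item for all $n<|s|$, we have $k_0+n\leq k$ and $D_{k_0+n}(y)$ has shape $g^\tau_n$.
\end{itemize}
Then (R3) holds. Both conditions pass from $y$ to $p(y)$, so (R1) holds. For a site $z$ of $\tau$, any marker of $\tau$ is a descendant of $z_k$ for all large $k$. Thus every prefix of $\beta^\tau$ eventually satisfies both conditions at $z_k$, and every site is recurrent.

\emph{Phases.} By recurrence, among $x,p(x),p^2(x),\dots$ there is a last marker $x^*$ whose word is $s(x)$. Set $\theta(x)=(x-x^*)_1\bmod37$. If $s(x)=s(p(x))$, then $x^*=p(x)^*$, so (R2) holds.

Let $\tau(\omega)$ be the family of $\omega$. The map $\omega\mapsto g^{\tau(\omega)}$ is Borel, and the tower seen from $\omega$ is a Borel function of $\omega$ and of the sequence $(\zeta(g^{\tau(\omega+v)}))_{v\in\Z^2}$. It therefore has the same regularity as $\zeta$. \Cref{th:sim} turns it into an $X_T$-coloring.
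\end{proof}

\subsection{Proof of the reduction}\label{sec:reduction}

\paragraph*{The tree of an arithmetical relation}

Let $Q(g,z)$ be an arithmetical relation, where $g$ is a sequence of shapes and $z\in2^\N$. By \Cref{lem:spec}, the relation ``$g$ is rich and $Q(g,z)$'' is arithmetical. Put it in prenex form, and let $w\in\N^\N$ encode $z$ together with Skolem functions for its existential quantifiers. The remaining condition on $(g,w)$ is $\Pi^0_1$. So we can compute a tree $T(Q)$ such that:
\begin{itemize}
\item for each branch $(g,w)$, the sequence $g$ is rich and the set $z$ encoded in $w$ satisfies $Q(g,z)$;
\item if $g$ is rich and $Q(g,z)$ holds, choosing the least witnesses gives a branch $(g,w)$, which is a Borel function of $(g,z)$.
\end{itemize}

\paragraph*{Jump hierarchies}

Fix a $\Sigma^1_2$ set $E\subseteq\N$. By the Kleene--Brouwer normal form, there are linear orders $<_{n,a}$ on $\N$, uniformly computable from $n\in\N$ and $a\in2^\N$, such that
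\[n\in E\iff\text{$<_{n,a}$ is a well-order for some $a$}.\]
For $H\subseteq\N^2$, write $H_i=\{m:(i,m)\in H\}$. Let $Q_n(g,z)$ be the arithmetical relation stating that $z$ encodes a pair $(a,H)$ with
\begin{equation}\label{eq:jump}
H_i=\big(g\oplus\{(j,m)\in H: j<_{n,a}i\}\big)'\qquad\text{for all }i\in\N.
\end{equation}
Let $X_n=X_{T(Q_n)}$. This SFT is computable from $n$.

\begin{lemma}
$X_n\in\textbf{BD}$ if and only if $n\in E$.
\end{lemma}

\begin{proof}
Suppose that $<_{n,a}$ is a well-order. By transfinite recursion, each $g$ has a unique $H$ that satisfies \eqref{eq:jump}. The map $g\mapsto H$ has a Borel graph, so it is Borel. We obtain a Borel map $\zeta$ as in \Cref{prop:color}, and $X_n\in\textbf{BD}$.

Conversely, suppose that $X_n\in\textbf{BD}$. The disjoint union of the rotations $\Omega_\xi$ is a free Borel action on $I\times\T$, so it has a Borel $X_n$-coloring. Consider the set of recurrent points $(\xi,t)$ whose branch $(g,w)$ satisfies $\xi\in\Spec(g)$. It is Borel, and its sections over $I$ are non-meager by \Cref{lem:rotation}. \Cref{th:unif} thus gives a Borel map
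\[\xi\in I\ \longmapsto\ (g,a,H)\]
such that $g$ is rich, $\xi\in\Spec(g)$, and \eqref{eq:jump} holds.

This map is $\Delta^1_1$ in some parameter $b\in2^\N$. Choose $\xi\in I$ with $b\leq_T\xi$: take an irrational $\xi_1$ that computes $b$, then take $\xi_2$ outside a countable set. Let $(g,a,H)$ be the image of $\xi$. Then $H\in\Delta^1_1(\xi)$, and $\xi\leq_Tg$ by \Cref{lem:spec}. Hence $H$ and $H'$ belong to $\Delta^1_1(g)$.

Suppose that $<_{n,a}$ has an infinite descending sequence $(i_m)_{m\in\N}$. By \eqref{eq:jump}, the sets $A_m=H_{i_m}$ satisfy $g\leq_TA_m$ and $A'_{m+1}\leq_TA_m$. \Cref{th:EP} gives $H'\leq_TA_0\leq_TH$, which is impossible. So $<_{n,a}$ is a well-order, and $n\in E$.
\end{proof}

\Cref{th:main} follows.

\section{Baire measurable and measurable colorings}\label{sec:variants}

\subsection{\texorpdfstring{$\Pi^1_2$}{Pi12}-completeness for Baire measurable colorings}

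\begin{theorem}
For every $d\geq2$, \textbf{BaireD} is $\Pi^1_2$-complete.
\end{theorem}

\begin{proof}
By \Cref{prop:upper,prop:dim}, it is enough to prove hardness for $d=2$. Consider a statement $\forall y\,\exists z\,\varphi(n,y,z)$. Let $Q(g,z)$ say that $z$ encodes a sequence $(z_i)_{i\in\N}$ such that $\varphi(n,y,z_i)$ holds whenever the $i$-th oracle machine computes an element $y\in2^\N$ from $g$. This relation is arithmetical. Let $T=T(Q)$.

If the statement is true, every rich $g$ extends to a branch of $T$. \Cref{th:unif} gives an $\mathcal A$-measurable choice $\zeta$, and $X_T\in\textbf{BaireD}$ by \Cref{prop:color}.

Conversely, let $X_T\in\textbf{BaireD}$ and $y\in2^\N$. Choose $\xi\in I$ with $y\leq_T\xi$. By \Cref{lem:rotation}, there are a rich $g$ and a $z$ such that $Q(g,z)$ and $\xi\in\Spec(g)$. By \Cref{lem:spec}, $g$ computes $y$, so $\varphi(n,y,z_i)$ holds for some $i$.
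\end{proof}

\subsection{\texorpdfstring{$\Sigma^1_1$}{Sigma11}-completeness for measurable colorings}\label{sec:measure}

The arc $J$ in \Cref{lem:rotation} comes from the Baire property, and a measurable coloring need not provide one. In the measurable case, the quantifier over all actions can in fact be removed.

\begin{theorem}\label{th:fiid}
In every dimension, \textbf{MeasD} and \textbf{FiidD} have the same positive instances. For $d\geq2$, they are $\Sigma^1_1$-complete.
\end{theorem}

The shift on $[0,1]^{\Z^d}$ is free on a conull set, so $X\in\textbf{MeasD}$ implies $X\in\textbf{FiidD}$. For the converse, let $f:[0,1]^{\Z^d}\to X$ be a factor of i.i.d., let $\nu$ be its law, and let $m\geq1$ bound the diameters of the forbidden patterns.

\paragraph*{Moving a box towards a target}

Let $\Lambda=\{0,\dots,L-1\}^d$, and let $\partial\Lambda$ be the set of its sites within distance $m$ of its complement. Write $d_H$ for the Hamming distance on $\Sigma^\Lambda$, and call a pattern \emph{admissible} if it contains no forbidden pattern.

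For $u,w\in\Sigma^\Lambda$ with $u$ admissible, let $\rho(u,w)$ be the pattern closest to $w$ among the admissible patterns that agree with $u$ on $\partial\Lambda$, ties being broken lexicographically. If $u$ is not admissible, set $\rho(u,w)=u$. Replacing $u$ by $\rho(u,w)$ in any family of disjoint boxes preserves membership in $X$.

The next lemma rests on the concentration of factors of i.i.d., in the spirit of the blowing-up property of \cite{MS}.

\begin{lemma}\label{lem:conc}
If $u,w$ are independent with law $\nu|_\Lambda$, then $\Esp\,d_H(\rho(u,w),w)=o(L^d)$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. Choose a measurable equivariant map $f':[0,1]^{\Z^d}\to\Sigma^{\Z^d}$ of finite radius $r$ that differs from $f$ at the origin with probability at most $\varepsilon^2$. By Markov's inequality, the event $G=\{d_H(f|_\Lambda,f'|_\Lambda)\leq\varepsilon L^d\}$ has probability at least $1-\varepsilon$. Call $b\in\Sigma^{\partial\Lambda}$ \emph{heavy} if
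\[\Prob(G\text{ and }f|_{\partial\Lambda}=b)\geq\varepsilon|\Sigma|^{-|\partial\Lambda|}.\]
Then $u|_{\partial\Lambda}$ is heavy with probability at least $1-2\varepsilon$.

For a heavy $b$, let $\Delta_b$ be the distance to the set of admissible patterns that extend $b$. The random variable $\Delta_b(f'|_\Lambda)$ is at most $\varepsilon L^d$ with probability at least $\exp(-O(L^{d-1}))$. It is a function of $(L+2r)^d$ independent variables, each of which can change it by at most $(2r+1)^d$. By McDiarmid's inequality \cite{McDiarmid}, it falls $t$ or more below its mean with probability at most
\[\exp\big(-2t^2(L+2r)^{-d}(2r+1)^{-2d}\big).\]
Its mean is therefore at most $\varepsilon L^d+O(L^{d-1/2})$, uniformly in $b$. It follows that $\Esp\,\Delta_b(w)\leq(\varepsilon+\varepsilon^2+o(1))L^d$.

Finally, $d_H(\rho(u,w),w)=\Delta_b(w)$ for $b=u|_{\partial\Lambda}$, and $w$ is independent of $u$. The expectation in the statement is thus at most $(3\varepsilon+\varepsilon^2+o(1))L^d$.
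\end{proof}

\paragraph*{Coloring an arbitrary action}

\begin{proof}[Proof of \Cref{th:fiid}]
Let $\Omega$ be a free Borel action and $\mu$ a probability measure on $\Omega$. We choose sizes $L_1,L_2,\dots$ inductively, with corresponding cubes $\Lambda_n$. Set $R_n=m+L_1+\dots+L_{n-1}$. By \Cref{lem:conc}, we can take $L_n$ so large that
\begin{equation}\label{eq:L}
6dR_n/L_n\leq2^{-n}\qquad\text{and}\qquad 2(2R_n+1)^dL_n^{-d}\;\Esp\,d_H(\rho(u,w),w)\leq2^{-n}.
\end{equation}
Let $A_n$ be the set of lower corners of the boxes given by \Cref{th:markers}(3) for $L=L_n$. Draw a vector $t_n$ uniformly in a large cube, and a pattern $w_n$ with law $\nu|_{\Lambda_n}$, all draws being independent. The \emph{$n$-boxes} are the disjoint sets $a+t_n+\Lambda_n$, for $a\in A_n$. If $t_n$ ranges over a large enough cube, then every $\omega\in\Omega$:
\begin{itemize}
\item lies in no $n$-box with probability at most $2d/L_n$;
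\item lies at a given position $v\in\Lambda_n$ of an $n$-box with probability at most $2L_n^{-d}$.
\end{itemize}
So the event $G_n(\omega)$ that $B(\omega,R_n)$ is contained in an $n$-box fails with probability at most $6dR_n/L_n\leq2^{-n}$.

Let $c_n:\Omega\to\Sigma$ carry $w_n$ on every $n$-box and a fixed symbol elsewhere. For any $c:\Omega\to\Sigma$, let $\Phi_n(c)$ be obtained by replacing the content $u$ of each $n$-box by $\rho(u,w_n)$. Let $E_n(\omega)$ be the event that $G_n(\omega)$ holds and $\Phi_n(c_{n+1})=c_n$ on $B(\omega,R_n)$.

Condition on values of $t_n,t_{n+1}$ for which $G_n(\omega)$ and $G_{n+1}(\omega)$ hold. Since $R_{n+1}\geq L_n$, the $n$-box of $\omega$ lies in an $(n+1)$-box. Its content $u$ under $c_{n+1}$ thus has law $\nu|_{\Lambda_n}$ and is independent of $w_n$. Sum the probabilities of disagreement over the points of $B(\omega,R_n)$ and over their possible positions in $\Lambda_n$. By \eqref{eq:L}, we get
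\[\Prob(E_n(\omega)\text{ fails})\leq2^{-n}+2^{-n-1}+2^{-n}.\]
By the Borel--Cantelli lemma and Fubini's theorem, we can fix $(t_n,w_n)_{n\geq1}$ with the following two properties. Each $w_n$ appears in a configuration of $X$, and the invariant Borel set
\[\Omega'=\{\omega:\text{for every $v\in\Z^d$, $E_n(\omega+v)$ holds for all large $n$}\}\]
is $\mu$-conull.

Let $c^{(n)}=\Phi_1\circ\dots\circ\Phi_{n-1}(c_n)$. Its restriction to $B(\omega,m)$ depends only on the restriction of $c_n$ to $B(\omega,R_n)$. So $E_n(\omega)$ implies that $c^{(n+1)}=c^{(n)}$ on $B(\omega,m)$. It also implies that $c_n$ agrees on $B(\omega,R_n)$ with a configuration of $X$. As each $\Phi_j$ preserves $X$, the coloring $c^{(n)}$ is then admissible on $B(\omega,m)$.

Hence $c^{(n)}$ converges on $\Omega'$ to a Borel $X$-coloring. Coloring the remaining orbits by arbitrary elements of $X$ gives a $\mu$-measurable $X$-coloring of $\Omega$, so $X\in\textbf{MeasD}$.

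By \Cref{prop:upper,prop:dim}, it remains to prove hardness for $d=2$. Given a statement $\exists z\,\varphi(n,z)$, let $Q(g,z)=\varphi(n,z)$ and $T=T(Q)$. A witness $z$ gives a Borel map $\zeta$, so that $X_T\in\textbf{MeasD}$ by \Cref{prop:color}. Conversely, if $X_T\in\textbf{MeasD}$, then $T$ has a branch by \Cref{lem:rotation}, and this branch encodes a witness.
\end{proof}

\section{Open problems}

Our SFTs have very large alphabets and use the orientation of the grid. The problem can be restricted to the SFTs of graph homomorphisms from $\Z^2$ to a finite undirected graph. Its continuous version is then still $\Sigma^0_1$-complete, and the Borel version is also asked in \cite{GJKS}. We do not know whether towers can be simulated in this class.

A factor of i.i.d.\ is \emph{finitary} if the color of each site is almost surely determined by finitely many inputs. Some SFTs have a factor of i.i.d.\ but no finitary one~\cite{BBLW}. The colorings of \Cref{prop:color} consult infinitely many levels, both to define $g^\tau$ and to set the relays, so our proof does not cover this variant. We expect it to be $\Sigma^1_1$-complete.

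Finally, crosses and characters are specific to $\Z^d$. Does \textbf{BD} remain $\Sigma^1_2$-complete on every finitely generated amenable group that has decidable word problem and is not virtually cyclic?

\end{document}
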